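\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\newtheorem{cons}[thm]{Construction}
\newtheorem{setup}[thm]{Set up}

\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\gen}[1]{\langle{#1}\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Undecidable problems for surfaces in $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a non-geometric $3$--manifold and let $c$ be a loop that crosses the JSJ tori essentially. We construct a $\pi_1$--injective immersed surface $S$ in $N$ such that no algorithm decides membership in the double coset $\pi_1(S)\gen{c}$, and no algorithm decides whether a given element has a nontrivial power in $\pi_1(S)$. Thus the double coset membership problem is decidable exactly for the geometric $3$--manifolds. The proof shows that every Collatz-like permutation of $\Z$ is a return map of $c$ on the lifts of some surface.
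\end{abstract}

\maketitle

\section{Introduction}

The membership problem for a finitely generated subgroup $H$ of a finitely generated group $G$ asks for an algorithm that recognizes the words representing elements of $H$. If $G$ has solvable word problem, then such an algorithm exists if and only if the distortion of $H$ in $G$ is bounded by a computable function.

Both questions have been answered for $3$--manifold groups. Friedl and Wilton \cite{FW16} solved the membership problem. Nguyen \cite{Ngu19}, extending work of Hruska--Nguyen \cite{HN19}, proved that the distortion of a surface subgroup is linear, quadratic, exponential or double exponential, and Nguyen--Sun \cite{NS20} proved the same for every finitely generated subgroup. The word and conjugacy problems are solvable as well (see the survey \cite{AFW15b}). These results suggest that the subgroups of a $3$--manifold group are algorithmically tame. However, they concern one subgroup at a time. In this paper we study the relative position of two subgroups.

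\begin{prob}
\label{prob:main}
Let $H$ and $K$ be finitely generated subgroups of the fundamental group of a $3$--manifold $N$, for instance the groups of immersed surfaces or loops. Can one decide whether a given element lies in the double coset $HK$? Can one decide whether $H\cap K$ is trivial? How do the answers depend on the JSJ decomposition of $N$?
\end{prob}

In topological terms, the first question asks whether an arc running from one immersed submanifold to another can be deformed to a given arc, with its endpoints sliding along the submanifolds.

When $N$ is geometric, double cosets are separable, by theorems of Lennox--Wilson \cite{LW79}, Niblo \cite{Nib92} and Minasyan--Mineh \cite{MM25}. The first question then has a positive answer. When $N$ is non-geometric, the JSJ tori cut it into hyperbolic and Seifert fibered \emph{blocks}. We call an element of $\pi_1(N)$ \emph{crossing} if none of its nontrivial powers is conjugate into the fundamental group of a block. Crossing elements always exist. An \emph{almost fiber surface} is a $\pi_1$--injective immersed surface assembled from virtual fibers of blocks (see Definition~\ref{defn:almostfiber}). Its boundary circles are allowed to lie on JSJ tori.

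Our main theorem says that both questions have a negative answer in every non-geometric manifold, already for one fixed surface and a loop.

\begin{thm}[Double cosets in $3$--manifold groups]
\label{thm:main}
Let $N$ be a compact, orientable, irreducible $3$--manifold with empty or toroidal boundary.
\begin{enumerate}
\item If $N$ is geometric, then there is an algorithm which, given $g\in\pi_1(N)$ and finite generating sets of subgroups $H$ and $K$, decides whether $g\in HK$.
\item If $N$ is non-geometric and $c\in\pi_1(N)$ is any crossing element, then there is an almost fiber surface $S\looparrowright N$ whose group $H=\pi_1(S)$ has the following properties.
\begin{enumerate}
\item No algorithm decides whether a given element of $\pi_1(N)$ lies in $H\gen{c}$.
\item No algorithm decides whether a given conjugate of $c$ has a nontrivial power in $H$.
\end{enumerate}
\end{enumerate}
\end{thm}

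The new statement is (2). Undecidable problems about subgroups have usually come from Mihailova's subgroups of $F_2\times F_2$ \cite{Mih58}, and no $3$--manifold group contains $F_2\times F_2$. The closest earlier results that we know are the following. Lohrey and Steinberg \cite{LS08} found a \emph{submonoid} with undecidable membership in the right-angled Artin group of the path on four vertices, which is a graph manifold group. Kazachkov \cite{Kaz26} recently found \emph{subgroups} with undecidable membership in the right-angled Artin groups of cycles of length at least five, which are not $3$--manifold groups. Sun \cite{Sun19} proved that $\pi_1(N)$ is subgroup separable if and only if $N$ is geometric. Theorem~\ref{thm:main} draws the same dividing line for decidability. This does not follow from Sun's theorem, since membership in a non-separable subgroup of $\pi_1(N)$ is still decidable \cite{FW16}.

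The mechanism behind Theorem~\ref{thm:main} is the \emph{spirality} of Rubinstein--Wang \cite{RW98} and Liu \cite{Liu17}. When a path is lifted to the cover of $N$ corresponding to $S$, its height above $S$ is rescaled by a rational factor in each block. In \cite{HN19,Ngu19}, this rescaling is what makes a non-separable surface exponentially or double exponentially distorted. We use a second feature of the lift: the piece of $S$ over which it travels next can depend on the residue class of its height. Rescaling and branching together are enough to carry out any computation.

To make this precise, call a permutation of $\Z$ a \emph{Conway permutation} if, for some modulus, it is affine and increasing on every residue class.

\begin{thm}[Surfaces with a prescribed return map]
\label{thm:return}
Let $c$ be a crossing element in the fundamental group of a non-geometric $3$--manifold $N$. There is an element $z\in\pi_1(N)$ with the following property. For every Conway permutation $f$ there are an almost fiber surface $S\looparrowright N$ and an integer $k\ge1$ such that, with $H=\pi_1(S)$,
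\begin{enumerate}
\item the cosets $Hz^m$, for $m\in\Z$, are pairwise distinct;
\item $Hz^mc^k=Hz^{f(m)}$ for all $m\in\Z$;
\item $Hz^mc^j\ne Hz^{m'}$ for all $m,m'\in\Z$ and $0<j<k$.
\end{enumerate}
\end{thm}

For example, $f$ may be Collatz's permutation $2m\mapsto 3m$, $4m\pm1\mapsto 3m\pm1$. The old question of whether the orbit of $8$ is finite \cite{Con13} is thus equivalent to the question of whether a certain loop has a power in a certain surface group. The loop and the surface can be placed in the exterior of any satellite knot.

We cannot require $S$ to be properly immersed in general, because some closed graph manifolds contain no closed $\pi_1$--injective surface of negative Euler characteristic \cite{Neu01}. Nevertheless, the phenomenon does occur for closed surfaces.

\begin{thm}
\label{thm:closed}
There are a closed graph manifold $N$ with two blocks, a closed horizontal surface $S\looparrowright N$, and an element $c\in\pi_1(N)$ for which \textup{(a)} and \textup{(b)} of Theorem~\ref{thm:main} hold.
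\end{thm}

We give two applications outside $3$--manifold topology. Delgado, Ventura and Zakharov \cite{DVZ18} solved the subgroup intersection problem for the right-angled Artin groups whose graphs have no induced square and no induced path on four vertices. We show that their hypothesis is necessary.

\begin{cor}
\label{cor:raag}
Let $G$ be the right-angled Artin group of a finite graph $\Gamma$. There is an algorithm deciding whether two finitely generated subgroups of $G$ intersect trivially if and only if $\Gamma$ has no induced square and no induced path on four vertices.
\end{cor}

Nguyen \cite{Ngu26} computed the distortion of all finitely generated subgroups of free-by-cyclic groups with linearly growing unipotent monodromy. For faster polynomial growth, Dison and Riley \cite{DR13} found subgroups with Ackermannian distortion in the hydra groups
\[
G_d=\gen{a_1,\dots,a_d,t\mid t^{-1}a_1t=a_1,\ t^{-1}a_it=a_ia_{i-1}\text{ for }i>1}.
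\]
It turns out that no computable bound holds even for $G_3$, whose monodromy grows quadratically.

\begin{cor}
\label{cor:hydra}
For every $d\ge3$, the group $G_d$ has a finitely generated subgroup whose distortion is not bounded by any computable function.
\end{cor}

\subsection{Overview}
Section~\ref{sec:prelim} fixes terminology on decision problems and Conway maps. Section~\ref{sec:manifolds} collects the facts on virtual fibers that we need. In Section~\ref{sec:machine} we construct a Conway permutation with non-recursive orbits. Theorem~\ref{thm:return} is proved in Section~\ref{sec:return}, and the remaining results are deduced in Section~\ref{sec:together}.

\section{Preliminaries}
\label{sec:prelim}

In this section, we introduce Conway maps and record two standard facts on double cosets. A set is \emph{recursive} if some algorithm decides membership in it. We write $\N=\{0,1,2,\dots\}$.

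\begin{defn}
A partially defined map $F$ from $\Z$ to $\Z$ is a \emph{Conway map} if there is an integer $Q\ge1$ such that the domain of $F$ is a union of residue classes modulo $Q$, and on each of them
\[
F(Qm+r)=q_rm+t_r
\]
for some integers $q_r\ge1$ and $t_r$.
\end{defn}

Conway \cite{Con72} discovered that iterating such maps can simulate arbitrary computations. The bijective ones have been studied by Kohl \cite{Koh08}.

\begin{rem}
\label{rem:conway}
The modulus $Q$ may be replaced by any multiple, and this multiplies all the $q_r$ by the same factor. The image of a Conway map is a finite union of residue classes, and the inverse of an injective Conway map is a Conway map. For a finite set $I=\{0,\dots,d-1\}$, we identify $I\times\Z$ with $\Z$ by $(i,m)\mapsto dm+i$. In this way we can speak of Conway maps on a finite union of copies of $\Z$.
\end{rem}

A subset of a group is \emph{separable} if it is closed in the profinite topology.

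\begin{lem}
\label{lem:separable}
Let $G$ be a finitely presented group in which $HK$ is separable for all finitely generated subgroups $H$ and $K$. Then an algorithm decides, given $g$ and generators of $H$ and $K$, whether $g\in HK$.
\end{lem}

\begin{proof}
Run two searches in parallel. One looks for a proof that $g=hk$ with $h\in H$ and $k\in K$. The other looks for a homomorphism to a finite group under which the image of $g$ is outside the image of $HK$. Exactly one of the searches succeeds.
\end{proof}

The next lemma is the usual way of detecting a set by a commuting letter.

\begin{lem}
\label{lem:letter}
Let $H\le G$ and $c\in G$, and let $\hat G=\gen{G,s\mid sc=cs}$. An element $g\in G$ lies in $H\gen c$ if and only if $gsg^{-1}\in\gen{H,s}$.
\end{lem}

\begin{proof}
If $g=hc^j$ with $h\in H$, then $gsg^{-1}=hsh^{-1}$. For the converse, let $G$ act on the right on $(H\backslash G)\times\Z/2$ through the first factor. Let $s$ fix $(Hg,\epsilon)$ if $g\in H\gen c$, and send it to $(Hg,\epsilon+1)$ otherwise. This permutation commutes with $c$, so we obtain an action of $\hat G$. The point $(H,0)$ is fixed by $\gen{H,s}$, and it is moved by $gsg^{-1}$ whenever $g\notin H\gen c$.
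\end{proof}

\section{Virtual fibers in non-geometric 3-manifolds}
\label{sec:manifolds}

In this section, we explain how to assemble covers of blocks into a surface, and we determine how freely a virtual fibration can be prescribed at the two ends of an arc. From now on $N$ is compact, connected, orientable and irreducible, with empty or toroidal boundary. Its blocks are the compact manifolds obtained by cutting along the JSJ tori.

If $x$ is a point of a covering space and $\delta$ is a path starting at the image of $x$, then $x\cdot\delta$ denotes the endpoint of the lift of $\delta$ that starts at $x$. For a loop $g$ we also write $xg$. Thus fundamental groups act on fibers on the right.

\begin{setup}
\label{setup:blocks}
Every non-geometric manifold has a finite regular cover in which each block is either hyperbolic or a product $\Sigma\times S^1$ with $\chi(\Sigma)<0$, and in which the Seifert fibers on the two sides of a JSJ torus are never parallel (see \cite[Chapter~3]{AFW15a}). In this section we assume that $N$ itself has this form.
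\end{setup}

\begin{defn}
Let $M$ be a block and let $A'$ be a finite index subgroup of $\pi_1(M)$. A class $\varphi\in\Hom(A',\Q)$ is \emph{fibered} if a positive multiple of it is induced by a fibration of the corresponding finite cover over the circle. The cover of $M$ corresponding to $\ker\varphi$ is then a product $F\times\R$, where $F$ is a compact connected surface, called a \emph{virtual fiber} of $M$. We orient the factor $\R$ using $\varphi$. Each boundary component of $F\times\R$ is an open annulus, and so has a well-defined \emph{upper end}.
\end{defn}

\begin{rem}
\label{rem:facts}
We use the following known facts.
\begin{enumerate}
\item The fibered classes form an open subset of $\Hom(A',\Q)$ \cite{Thu86}. The restriction of a fibered class to a finite index subgroup is fibered.
\item If $M=\Sigma\times S^1$, then a class is fibered if and only if it is nonzero on a power of the Seifert fiber.
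\item If $M$ is hyperbolic and $\varphi\in\Hom(A',\Q)$, then the restriction of $\varphi$ to some finite index subgroup is a limit of fibered classes. This is Agol's criterion \cite[Theorem~5.1]{Ago08}, which applies by Wise's theorem that $\pi_1(M)$ is virtually compact special \cite{Wis21}.
\item If $M$ is hyperbolic, then every geometrically finite subgroup of $\pi_1(M)$ is a retract of a finite index subgroup (\cite{Wis21} and \cite{CDW12}).
\end{enumerate}
\end{rem}

\begin{defn}
\label{defn:almostfiber}
An \emph{almost fiber surface} is a $\pi_1$--injective immersion $S\looparrowright N$ of a compact, connected, orientable surface which is obtained from finitely many virtual fibers of blocks by joining some of their boundary circles in pairs across JSJ tori. These are the clean almost fiber surfaces of \cite{Ngu19}. In a graph manifold they are also called \emph{horizontal}.
\end{defn}

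\begin{lem}
\label{lem:gluing}
Take finitely many covers $F_v\times\R$ of blocks, where the $F_v$ are virtual fibers. Glue some disjoint pairs of their boundary annuli. Assume that the annuli in each pair lie over the two sides of one JSJ torus, and that they are glued by an isomorphism of covers of that torus which matches the upper ends. Let $Y$ be a component of the result.

Then $Y\to N$ extends to a connected covering space $N_Y\to N$ such that $\pi_1(Y)\to\pi_1(N_Y)$ is an isomorphism. Moreover, $\pi_1(Y)$ is the group of an almost fiber surface whose pieces are the $F_v$ contained in $Y$.
\end{lem}

\begin{proof}
Let $E$ be an unglued annulus of $Y$ that lies over a JSJ torus. The cover of $N$ corresponding to $\pi_1(E)$ contains a copy of $E$. This copy separates the cover into two halves, each with fundamental group $\pi_1(E)$, because a JSJ plane separates $\tilde N$ into two simply connected halves. Attach to $Y$, along $E$, the half that lies on the other side of the torus. Doing so for every such $E$ produces a covering space of $N$, and by van Kampen's theorem it does not change the fundamental group.

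Next isotope the surfaces $F_v\times\{0\}$ near their boundaries so that they meet along a core circle in each glued annulus. Their union $S$ is embedded in $Y$. It is two-sided because upper ends are matched, and hence it is orientable. By van Kampen's theorem again, $\pi_1(S)\to\pi_1(Y)$ is an isomorphism. The projection of $S$ to $N$ is the required surface.
\end{proof}

Let $\alpha$ be an \emph{essential arc} in a block $M$, that is, a path with endpoints on $\partial M$ that is not homotopic into $\partial M$ relative to its endpoints. Put $A=\pi_1(M,\alpha(0))$. Let $C$ and $C'$ be the groups of the boundary tori based at $\alpha(0)$ and $\alpha(1)$. We regard $C'$ as a subgroup of $A$ by means of $\alpha$. Since $\alpha$ is essential, $C$ and $C'$ are distinct peripheral subgroups of $A$, although they may be conjugate.

\begin{lem}
\label{lem:independent}
There are finite index subgroups $C_*\le C$ and $C'_*\le C'$ with the following property. Let $z,u\in C_*$ be independent, and let $z',u'\in C'_*$ be independent. If $M$ is Seifert fibered, assume that $z=z'$ is a power of the Seifert fiber. Then there is a finite index subgroup $A_1\le A$ such that
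\begin{enumerate}
\item $A_1\cap C=\gen{z,u}$ and $A_1\cap C'=\gen{z',u'}$;
\item every function from the set $\{z,u,z',u'\}$ to an abelian group extends to a homomorphism on $A_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $D=\gen{z,u}$, $D'=\gen{z',u'}$ and $P=\gen{D,D'}$. We first identify $P$ and show that it is a retract of a finite index subgroup $A_1$.

Suppose that $M$ is hyperbolic. Choose disjoint closed discs in the sphere at infinity around the fixed points of $C$ and $C'$. All but finitely many elements of each group map the complement of the corresponding disc into its interior. Choose $C_*$ and $C'_*$ to contain none of the nontrivial exceptions. By Klein's combination theorem, $P=D*D'$ and $P$ is geometrically finite. The retraction exists by Remark~\ref{rem:facts}(4).

Suppose that $M=\Sigma\times S^1$, and take $C_*=C$ and $C'_*=C'$. The images of $u$ and $u'$ in the free group $\pi_1(\Sigma)$ do not commute. By Hall's theorem \cite{Hal49}, they belong to a basis of a finite index subgroup of $\pi_1(\Sigma)$. Lift this basis to $A$, using $u$ and $u'$ as the first two lifts. The lifts freely generate a subgroup $L$. The finite index subgroup $A_1=\gen z\times L$ retracts onto $P=\gen z\times\gen{u,u'}$.

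In both cases (2) follows from the description of $P$. To prove (1), let $\rho\colon A_1\to P$ be the retraction and let $g\in A_1\cap C$. Then $\rho(g)$ centralizes $D$. As $D$ is its own centralizer in $P$, we have $\rho(g)\in D$. Some positive power $g^j$ lies in $D$, so $\rho(g)^j=g^j$. Since $C\cong\Z^2$, it follows that $g=\rho(g)\in D$. The same argument applies to $C'$.
\end{proof}

A rational class on a finite index subgroup of $A$ determines, by restriction and linearity, a pair $(\psi,\psi')\in\Hom(C,\Q)\times\Hom(C',\Q)$. We call this pair its \emph{boundary value}. Let $V_\alpha$ be the space of all pairs if $M$ is hyperbolic, and the space of pairs that agree on the Seifert fiber otherwise. Every boundary value lies in $V_\alpha$.

\begin{lem}
\label{lem:dense}
The boundary values of fibered classes form an open dense subset $U_\alpha$ of $V_\alpha$.
\end{lem}

\begin{proof}
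Fix a subgroup $A_1$ as in Lemma~\ref{lem:independent}. By (2) of that lemma, the boundary value map $\Hom(A',\Q)\to V_\alpha$ is surjective for every finite index subgroup $A'\le A_1$. A linear surjection is an open map. By Remark~\ref{rem:facts}(1), the set $U_\alpha$ is a union of images of open sets under these maps, so it is open. It is dense by Remark~\ref{rem:facts}(2) and (3).
\end{proof}

\section{A permutation with non-recursive orbits}
\label{sec:machine}

In this section, we prove the following proposition. The proof uses standard techniques: Conway's encoding of counters by exponents of primes \cite{Con72}, and the method of Lecerf and Bennett for making a computation reversible by recording its history \cite{Lec63,Ben73}, which Morita applied to counter machines \cite{Mor96}. We give the details because we need a bijection with one non-recursive orbit.

\begin{prop}
\label{prop:permutation}
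There is a Conway permutation $f$ of $\Z$ such that neither the orbit $\{f^j(0)\mid j\in\Z\}$ nor the set of periodic points of $f$ is recursive.
\end{prop}

A \emph{counter machine} has a finite set $I$ of states and finitely many counters $v_1,\dots,v_\kappa$. A \emph{configuration} is a pair $(i,v)\in I\times\N^\kappa$. An \emph{instruction} from a state $i$ to a state $j$ is a partial map $(i,v)\mapsto(j,v+w)$ with $w\in\Z^\kappa$ fixed. Its domain is given by one condition on each counter, of the form $v_l=b$ or $v_l\ge b$, and these conditions must guarantee that $v+w\in\N^\kappa$. The image of an instruction is given by conditions of the same form.

A machine has finitely many instructions, with pairwise disjoint domains. It is \emph{reversible} if their images are pairwise disjoint as well. It \emph{halts} from a configuration if it eventually reaches one to which no instruction applies. By Minsky's theorem \cite{Min67}, there is a machine whose \emph{halting set}, the set of configurations from which it halts, is not recursive.

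\begin{lem}
\label{lem:reversible}
There is a reversible counter machine with non-recursive halting set in which one counter, the \emph{clock}, is increased by $1$ by every instruction.
\end{lem}

\begin{proof}
Start with Minsky's machine, and number its instructions $0,\dots,d-1$. Add two counters $h$ and $y$, a state $\mu_e$ for each instruction $e$, and a state $\nu_j$ for each old state $j$. Replace the instruction $e$, from $i$ to $j$, by the first three instructions below. For each old state $j$, add the last two.
\[
\begin{array}{lll}
\text{states}&\text{condition}&\text{effect}\\ \hline
i\to\mu_e&\text{that of $e$, and $y=0$}&\text{that of $e$}\\
\mu_e\to\mu_e&h\ge1&(h,y)\mapsto(h-1,y+1)\\
\mu_e\to\nu_j&h=0&h\mapsto h+e\\
\nu_j\to\nu_j&y\ge1&(h,y)\mapsto(h+d,y-1)\\
\nu_j\to j&y=0&\text{none}
\end{array}
\]
The domains are pairwise disjoint. The two images in the state $\mu_e$ satisfy $y=0$ and $y\ge1$ respectively. The images in the state $\nu_j$ satisfy $h=e$ for distinct $e<d$, or $h\ge d$. Only one instruction enters each old state. Hence the new machine is reversible.

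If $e$ takes $(i,v)$ to $(j,v')$, then the new machine goes from $(i,v,h,0)$ to $(j,v',dh+e,0)$. So it halts from $(i,v,0,0)$ exactly when the old machine halts from $(i,v)$. Adding a clock affects neither this property nor reversibility.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:permutation}]
Take the machine of Lemma~\ref{lem:reversible}, and assign distinct primes $\pi_1,\dots,\pi_\kappa$ to its counters. Let $X=I\times\Z$. For $(i,m)\in X$, read the exponent of $\pi_l$ in $m$ as the value of the $l$th counter. When $m=0$ all exponents are $\infty$; this value satisfies every condition $v_l\ge b$ and no condition $v_l=b$. An instruction now acts by
\[
(i,m)\mapsto\bigl(j,\,m\,\pi_1^{w_1}\cdots\pi_\kappa^{w_\kappa}\bigr)
\]
on a finite union of residue classes. Two conditions that are incompatible on $\N$ remain so on $\N\cup\{\infty\}$. Hence the instructions together define an injective Conway map $F$ on $X$.

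Let $\Omega$ be the complement of the domain of $F$. Let $W$ be the set of points whose forward orbit reaches $\Omega$, including the points of $\Omega$. Then $W$ is not recursive. For $\omega\in\Omega$ put
\[
R(\omega)=\{\omega,F^{-1}(\omega),F^{-2}(\omega),\dots\},
\]
where the list continues as long as it is defined. The list has no repetitions, since $F$ is injective and undefined at $\omega$. It is also finite. If the integer coordinate of $\omega$ is nonzero, this is because the clock decreases along the list. Otherwise the list stays in the finite set $I\times\{0\}$. The sets $R(\omega)$ partition $W$.

Given a permutation $\sigma$ of $\Omega$ that is a Conway map, define $f_\sigma$ on $\{+,-\}\times X$ by
\begin{align*}
f_\sigma(+,x)&=\begin{cases}(+,F(x))&\text{if $x\notin\Omega$,}\\(-,\sigma(x))&\text{if $x\in\Omega$,}\end{cases}\\
f_\sigma(-,x)&=\begin{cases}(-,F^{-1}(x))&\text{if $x$ is in the image of $F$,}\\(+,x)&\text{otherwise.}\end{cases}
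\end{align*}
Every point has exactly one preimage, so $f_\sigma$ is a Conway permutation by Remark~\ref{rem:conway}. Starting from $(-,\omega)$, it runs through $\{-\}\times R(\omega)$, then through $\{+\}\times R(\omega)$, and then arrives at $(-,\sigma(\omega))$.

First let $\sigma$ be the identity. Then $(+,x)$ is periodic if $x\in W$. If $x\notin W$ has nonzero integer coordinate, then $(+,x)$ is not periodic, because the clock increases forever. So the set of periodic points of $f_\sigma$ is not recursive.

Next identify $X$ with $\Z$, so that $\Omega$ is a nonempty periodic set of integers. Let $\sigma$ send each element of $\Omega$ to the next larger one. This is a Conway map with a single orbit. Hence the non-recursive set $\{+,-\}\times W$ is a single orbit of $f_\sigma$.

Let $f$ be the disjoint union of these two permutations, regarded as a permutation of $\Z$. After conjugating by a translation, the non-recursive orbit contains $0$.
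\end{proof}

\section{Surfaces with a prescribed return map}
\label{sec:return}

In this section, we prove Theorem~\ref{thm:return}. We build the cover of $N$ corresponding to $S$ as one would build a circuit. The wires are annuli covering a JSJ torus, and the signal carried by a wire is the integer position of a point along it. The gates are unions of covers of blocks, and following the loop carries a signal through one gate. We need only one kind of gate, which we call a switch. It removes the last digit of the signal in base $q$, uses that digit to select an output, and appends a digit in base $p$.

Until the proof of the theorem itself, $N$ is as in Set up~\ref{setup:blocks}.

\subsection{Covers of a block}

Let $\alpha$ be an essential arc in a block $M$, and let $A$, $C$ and $C'$ be as in Section~\ref{sec:manifolds}.

\begin{defn}
\label{defn:frame}
Let $z,u\in C$ and $z',u'\in C'$. The quadruple $(z,u;z',u')$ is a \emph{frame} for $\alpha$ if there are a finite index subgroup $A_0\le A$, a fibered class $\varphi\colon A_0\to\Q$ and a homomorphism $\theta\colon A_0\to\Z$ such that
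\begin{enumerate}
\item $z,u$ is a basis of $A_0\cap C$, and $z',u'$ is a basis of $A_0\cap C'$;
\item $\varphi(z)=\varphi(u)=\varphi(z')=\varphi(u')=1$;
\item $\theta(u)=1$ and $\theta(z)=\theta(z')=\theta(u')=0$.
\end{enumerate}
\end{defn}

In the next lemma we perturb a fibered class at one of two homologically independent tori. Sun used this device to produce non-separable surfaces \cite{Sun19}.

\begin{lem}[Crossing a block]
\label{lem:piece}
Let $(z,u;z',u')$ be a frame for $\alpha$. For all positive integers $p$ and $q$ with $p/q$ sufficiently close to $1$, there are a cover $F\times\R$ of $M$, where $F$ is a virtual fiber, a point $x$ over $\alpha(0)$, and points $y_0,\dots,y_{q-1}$ over $\alpha(1)$, with the following properties.
\begin{enumerate}
\item The points $x,y_0,\dots,y_{q-1}$ lie on pairwise distinct boundary annuli.
\item The stabilizer of $x$ in $C$ is $\gen{z^pu^{-q}}$, and the stabilizer of each $y_s$ in $C'$ is $\gen{z'u'^{-1}}$.
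\item $xu^sz^m\cdot\alpha=y_sz'^m$ for all $0\le s<q$ and $m\in\Z$.
\item As $m\to+\infty$, the points $xz^m$ and $y_sz'^m$ tend to the upper ends of their annuli.
\end{enumerate}
\end{lem}

We call this cover the \emph{piece of type $(p,q)$}.

\begin{proof}
Let $\xi=\varphi+(p/q-1)\theta$. By Remark~\ref{rem:facts}(1), this class is fibered when $p/q$ is close to $1$, and that is the only condition we need. We have $\xi(u)=p/q$ and $\xi(z)=\xi(z')=\xi(u')=1$. Put
\[
K=\{\,g\in A_0\mid \theta(g)\in q\Z\text{ and }\xi(g)=0\,\}.
\]
This is the kernel of the fibered class $\xi$ on the finite index subgroup $\theta^{-1}(q\Z)$, so the corresponding cover of $M$ has the form $F\times\R$. Note that $K$ is normal in $A_0$.

Identify the fiber over $\alpha(0)$ with $K\backslash A$, and identify the fiber over $\alpha(1)$ with the same set by lifting $\alpha$. Let $x$ be the coset $K$ over $\alpha(0)$, and let $y_s$ be the coset $Ku^s$ over $\alpha(1)$.

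The stabilizers in (2) are $K\cap C$ and $K\cap C'$. An element $z^iu^j$ lies in $K$ if and only if $q$ divides $j$ and $i+jp/q=0$. An element $z'^iu'^j$ lies in $K$ if and only if $i+j=0$. This proves (2). Since $z$ and $z'$ have the same image in $A_0/K$, we have $Ku^sz^m=Ku^sz'^m$, which is (3). Statement (4) holds because $\xi(z)$ and $\xi(z')$ are positive.

It remains to prove (1). Suppose that $x$ and $y_s$ lie on the same annulus. Then their images lie on the same boundary torus of the cover corresponding to $A_0$, so $A_0\cap C$ and $A_0\cap C'$ are conjugate in $A_0$. This is impossible, because $\theta$ vanishes on the second group and not on the first. Now suppose that $y_r$ and $y_s$ lie on the same annulus. Then $u^r=gu^sg'$ for some $g\in K$ and $g'\in C'$. It follows that $g'\in A_0\cap C'$, so $\theta(g')=0$ and $r-s=\theta(g)\in q\Z$. Thus $r=s$.
\end{proof}

\subsection{Switches}

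\begin{setup}
\label{setup:loop}
Let $\gamma=\alpha_1\cdots\alpha_n$ be a loop in $N$, with indices read modulo $n$. We assume that $\alpha_i$ is an essential arc in a block $M_i$, and that $\gamma$ crosses a JSJ torus $T_i$ transversely at the point $b_i$ where $\alpha_i$ ends and $\alpha_{i+1}$ begins. Neither the blocks nor the tori need be distinct. Put $C_i=\pi_1(T_i,b_i)$. A \emph{framing} of $\gamma$ is a choice of elements $z_i^-,z_i^+\in C_i$ such that, for every $i$,
\begin{align*}
(z_{i-1}^+,z_{i-1}^-;\,z_i^-,z_i^+)&\quad\text{is a frame for $\alpha_i$, and}\\
(z_i^-,z_i^+;\,z_{i-1}^+,z_{i-1}^-)&\quad\text{is a frame for the reverse arc $\bar\alpha_i$.}
\end{align*}
\end{setup}

\begin{prop}
\label{prop:framing}
If $n\ge3$, then $\gamma$ has a framing.
\end{prop}

\begin{proof}
Choose independent elements $v_i^-,v_i^+\in C_i$ as follows. If $M_i$ is Seifert fibered, let both $v_{i-1}^+$ and $v_i^-$ be its oriented Seifert fiber. The remaining elements are arbitrary, subject to independence. This is possible by Set up~\ref{setup:blocks}.

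Let $V$ be the space of tuples $(\psi_i)\in\prod_i\Hom(C_i,\Q)$ such that $(\psi_{i-1},\psi_i)\in V_{\alpha_i}$ for all $i$. In the coordinates $\psi_i(v_i^\pm)$, it is defined by one equation $\psi_{i-1}(v_{i-1}^+)=\psi_i(v_i^-)$ for each Seifert fibered $M_i$. No coordinate occurs in two equations. Since $n\ge3$, only the equation of $M_i$ can involve two coordinates of the pair $(\psi_{i-1},\psi_i)$. Hence each projection $V\to V_{\alpha_i}$ is surjective.

By Lemma~\ref{lem:dense}, the preimage in $V$ of each $U_{\alpha_i}$ is open and dense. So there is a tuple in $V$, with all coordinates nonzero, such that each $(\psi_{i-1},\psi_i)$ is the boundary value of a fibered class $\varphi_i$ on a finite index subgroup $A_i'\le\pi_1(M_i)$. For a positive integer $\lambda$ put
\[
z_i^\pm=(v_i^\pm)^{\lambda/\psi_i(v_i^\pm)}.
\]
Choose $\lambda$ so divisible that the exponents are integers and that, for every $i$, the elements $z_{i-1}^\pm$ and $z_i^\pm$ lie in $A'_i$ and in the subgroups $C_*$ and $C'_*$ that Lemma~\ref{lem:independent} provides for $\alpha_i$. If $M_i$ is Seifert fibered, then $z_{i-1}^+$ and $z_i^-$ are the same power of its fiber.

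Apply Lemma~\ref{lem:independent} to $\alpha_i$ and these four elements, and let $A_0$ be the intersection of the resulting subgroup with $A'_i$. The restriction of $\varphi_i/\lambda$ to $A_0$ is fibered and takes the value $1$ on all four elements. The two homomorphisms $\theta$ needed for $\alpha_i$ and $\bar\alpha_i$ are given by Lemma~\ref{lem:independent}(2).
\end{proof}

Fix a framing of $\gamma$, with $n\ge2$, and put $z=z_0^+$. A pair $(p,q)$ of positive integers is \emph{admissible} if Lemma~\ref{lem:piece} provides a piece of type $(q,p)$ for $\bar\alpha_1$ and a piece of type $(p,q)$ for $\alpha_2$. Every pair with $p/q$ close enough to $1$ is admissible.

\begin{cons}[The switch of type $(p,q)$]
\label{cons:switch}
Let $(p,q)$ be admissible. Take the piece of type $(q,p)$ for $\bar\alpha_1$. It has one marked point over $b_1$, and $p$ marked points over $b_0$, which we call the \emph{inputs} $e_0,\dots,e_{p-1}$. Take also the piece of type $(p,q)$ for $\alpha_2$. It has one marked point over $b_1$, and marked points $y_0,\dots,y_{q-1}$ over $b_2$.

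Both marked points over $b_1$ have stabilizer $\gen{(z_1^+)^p(z_1^-)^{-q}}$ in $C_1$. So there is an isomorphism of covers of $T_1$ between their annuli that takes one point to the other. Glue by this isomorphism, and call the resulting point $x$.

Each $y_s$ has stabilizer $\gen{z_2^+(z_2^-)^{-1}}$ in $C_2$. Attach to its annulus a separate chain of pieces of type $(1,1)$ for the arcs $\alpha_3,\dots,\alpha_n$, again matching marked points. The last marked point in the chain lies over $b_n=b_0$, and we call it the \emph{output} $o_s$. If $n=2$, we put $o_s=y_s$.
\end{cons}

On each of the annuli just mentioned, some positive powers of $z_i^-$ and $z_i^+$ act in the same way. By Lemma~\ref{lem:piece}(4), all the gluings therefore match upper ends. The inputs and outputs lie on pairwise distinct unglued annuli, and each of them has stabilizer $\gen{z_0^+(z_0^-)^{-1}}$ in $C_0$.

\begin{lem}[Crossing a switch]
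\label{lem:switch}
In the switch of type $(p,q)$ we have
\[
e_rz^{qm+s}\cdot\gamma=o_sz^{pm+r}
\]
for all $0\le r<p$, $0\le s<q$ and $m\in\Z$. The lift of $\gamma$ joining these points stays in the switch, and meets the input and output annuli only at its endpoints.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:piece}(3) for $\bar\alpha_1$, and then by the description of the stabilizer of $x$,
\[
e_rz^{qm+s}\cdot\alpha_1=x\,(z_1^+)^r(z_1^-)^{qm+s}=x\,(z_1^-)^s(z_1^+)^{pm+r}.
\]
By Lemma~\ref{lem:piece}(3) for $\alpha_2$, that arc carries this point to
\[
y_s(z_2^-)^{pm+r}=y_s(z_2^+)^{pm+r}.
\]
Each piece of type $(1,1)$ passes the exponent on unchanged in the same way.
\end{proof}

\subsection{Wiring the switches}

An output $o$ and an input $e$ lie over opposite sides of $T_0$ and have the same stabilizer. So for any $t\in\Z$ we may glue their annuli by the isomorphism that identifies $oz^m$ with $ez^{m+t}$. This gluing matches upper ends. We call it a \emph{wire with offset $t$}. The offset is $0$ unless we say otherwise. We refer to $ez^m$ and $oz^m$ as the \emph{signal $m$} at $e$ and at $o$.

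\begin{prop}
\label{prop:circuit}
For every Conway permutation $f$, there are a connected space $Y$ obtained by wiring finitely many switches, a point $x_0\in Y$ over $b_0$, and an integer $L\ge1$ with the following properties. The points $x_0z^m$ are pairwise distinct. The loop $\gamma^L$ lifts to a path in $Y$ from $x_0z^m$ to $x_0z^{f(m)}$, which meets the annulus containing $x_0$ only at its endpoints.
\end{prop}

\begin{proof}
Choose $B$ such that $(p,q)$ is admissible whenever $p,q\ge B$ and $\abs{p-q}\le1$. Write
\[
f(Qm+r)=q_rm+t_r\qquad\text{for $0\le r<Q$.}
\]
By Remark~\ref{rem:conway}, we may assume that $Q$ and all the $q_r$ are at least $B$. Let $Q'$ be a common multiple of the $q_r$. Since $f$ is a bijection, the progressions $q_r\Z+t_r$ partition $\Z$. Hence each residue class $s$ modulo $Q'$ lies in exactly one of them, whose index we denote by $r(s)$. Choose $\ell\ge1$ and, for each $r$, integers
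\[
Q=k_{r,0},\ k_{r,1},\ \dots,\ k_{r,\ell}=q_r,
\]
all at least $B$, with consecutive terms differing by at most $1$.

We arrange the switches in four stages. As we do so, we use Lemma~\ref{lem:switch} to follow a signal $w=Qm+r$, where $0\le r<Q$.

\textbf{Stage 1: read the residue.} Take one switch of type $(Q,Q)$, and let $x_0$ be its input $e_0$. The signal $w$ at $x_0$ becomes the signal $Qm$ at the output $o_r$.

\textbf{Stage 2: rescale.} To each output $o_r$, wire a chain of $\ell$ switches, of types $(k_{r,j},k_{r,j-1})$ for $j=1,\dots,\ell$, using only their inputs $e_0$ and outputs $o_0$. The $j$th switch turns the signal $k_{r,j-1}m$ into $k_{r,j}m$. So our signal leaves the $r$th chain as $q_rm$.

\textbf{Stage 3: translate and sort.} Wire the end of the $r$th chain, with offset $t_r$, to the input $e_0$ of a new switch $\Sigma_r$ of type $(Q',Q')$. Our signal enters $\Sigma_r$ as $f(w)$. Write $f(w)=Q'm'+s$ with $0\le s<Q'$, and note that $r(s)=r$. The signal leaves $\Sigma_r$ as $Q'm'$ at the output $o_s$.

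\textbf{Stage 4: merge.} Take one more switch of type $(Q',Q')$. For each $s$, wire the output $o_s$ of $\Sigma_{r(s)}$ to its input $e_s$. Our signal enters as $Q'm'$ at $e_s$, and leaves as $Q'm'+s=f(w)$ at $o_0$. Finally, wire this output to $x_0$.

No input or output is used twice. Every signal passes through $L=\ell+3$ switches before it first returns to the annulus of $x_0$. The points $x_0z^m$ are distinct because $\gen z$ meets the stabilizer $\gen{z_0^+(z_0^-)^{-1}}$ trivially.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:return}]
Let $N'\to N$ be a finite regular cover as in Set up~\ref{setup:blocks}, and let $d$ be the least positive integer with $c^d\in\pi_1(N')$. Since $c$ is crossing, $c^d$ acts without a fixed point on the tree dual to the JSJ decomposition of $N'$. So it is freely homotopic to a concatenation of essential arcs that crosses a JSJ torus at every junction.

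The statement of the theorem is invariant under conjugating $c$, $z$ and $H$ simultaneously. We may therefore assume that $c^d$ is represented by this concatenation. Let $\gamma$ be its third power. Then $\gamma$ is a loop in $N'$ as in Set up~\ref{setup:loop} with $n\ge3$. It has a framing by Proposition~\ref{prop:framing}, and we take $z=z_0^+$.

Given $f$, let $Y$, $x_0$ and $L$ be as in Proposition~\ref{prop:circuit}. By Lemma~\ref{lem:gluing}, the group $H=\pi_1(Y,x_0)$ is the group of an almost fiber surface in $N'$, which we project to $N$. By the same lemma, $Y$ embeds in the cover of $N'$ corresponding to $H$. The fiber of that cover is $H\backslash\pi_1(N')$, and $x_0$ is the coset $H$. Thus (1) and (2) hold with $k=3dL$.

Suppose that $Hz^mc^j=Hz^{m'}$ with $0<j<k$. Then $c^j\in\pi_1(N')$, so $d$ divides $j$. Hence the lift of $\gamma^L$ from $x_0z^m$ meets the annulus of $x_0$ at an interior point. This contradicts Proposition~\ref{prop:circuit}, and (3) follows.
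\end{proof}

\section{Double cosets in 3-manifold groups}
\label{sec:together}

In this section, we combine Sections~\ref{sec:machine} and~\ref{sec:return} to prove the remaining statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $N$ is geometric. Then $N$ is a Sol manifold, a Seifert fibered space or a hyperbolic manifold. Products of two finitely generated subgroups are separable in virtually polycyclic groups \cite{LW79}, in the groups of Seifert fibered spaces \cite{Nib92}, and in finitely generated Kleinian groups \cite{MM25}. So (1) follows from Lemma~\ref{lem:separable}.

Suppose that $N$ is non-geometric. Apply Theorem~\ref{thm:return} to the permutation $f$ of Proposition~\ref{prop:permutation}. Its three conclusions show that, for all integers $m$, $m'$ and $j$,
\[
Hz^mc^j=Hz^{m'}\iff\text{$k$ divides $j$ and $m'=f^{j/k}(m)$.}
\]
In particular, $z^m\in H\gen c$ if and only if $m$ lies in the orbit of $0$. Also, $z^mcz^{-m}$ has a nontrivial power in $H$ if and only if $m$ is periodic. Neither of these sets of integers is recursive, which proves (a) and (b).
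\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $M_1$ and $M_2$ be copies of the product of a pair of pants and a circle. Glue them along one boundary torus $T$, exchanging the base and fiber directions, and call the result $N_0$. Then
\[
\pi_1(N_0)=\gen{a_1,v_1,v_2,a_2\mid[a_1,v_1],\ [v_1,v_2],\ [v_2,a_2]},
\]
where $v_i$ is the Seifert fiber of $M_i$ and $\pi_1(T)=\gen{v_1,v_2}$. Let $c=\gamma=a_1a_2$. This is a loop as in Set up~\ref{setup:loop}, with $n=2$ and $T_0=T_1=T$.

We claim that $z_0^+=z_1^-=v_1$ and $z_1^+=z_0^-=v_2$ define a framing. For the arc $a_2$, the quadruple in question is $(v_2,v_1;v_2,a_2v_1a_2^{-1})$. Let $A_0$ be the index two subgroup of $\pi_1(M_2)$ on which the exponent sum of $a_2$ is even. It is the product of $\gen{v_2}$ and the free group with basis $v_1$, $a_2v_1a_2^{-1}$, $a_2^2$. So there are classes $\varphi$ and $\theta$ with the values required by Definition~\ref{defn:frame}. By Remark~\ref{rem:facts}(2), the class $\varphi+(p/q-1)\theta$ is fibered for all $p$ and $q$. The arcs $a_1$, $\bar a_1$ and $\bar a_2$ are symmetric. This proves the claim, and shows that every pair $(p,q)$ is admissible.

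In this example, the marked annuli of a piece are all of its annuli over $T$. To see this for $a_2$, choose $\varphi$ and $\theta$ to vanish on $a_2^2$. Then $(\varphi,\theta)$ maps both $A_0$ and $C=\pi_1(T)$ onto $\Z^2$, so $A_0=KC$ in the notation of Lemma~\ref{lem:piece}. The fiber $K\backslash A$ is therefore the union of $xC$ and $xC\cdot a_2$. Every point of $xC$ has the form $xv_1^sv_2^m$ with $0\le s<q$, so by Lemma~\ref{lem:piece}(3) the set $xC\cdot a_2$ lies on the annuli of the $y_s$. It follows that the only unglued annuli of a switch that lie over $T$ are those of its inputs and outputs.

Now apply Proposition~\ref{prop:circuit} to the permutation of Proposition~\ref{prop:permutation}. Add one further switch, with its type $(p,q)$ chosen so that the total numbers of inputs and outputs become equal. Wire the unused outputs bijectively to the unused inputs, and let $Y'$ be the component containing $x_0$. No annulus over $T$ is left unglued. So $Y'$ is a covering space of $N_0$, and the surface $S_0$ given by Lemma~\ref{lem:gluing} is properly immersed and horizontal.

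Let $N$ and $S$ be the doubles of $N_0$ and $S_0$ along their boundaries. Then $N$ is a closed graph manifold whose two blocks are the doubles of $M_1$ and $M_2$ along their tori in $\partial N_0$. The surface $S$ is closed and horizontal, and the double of $Y'$ is the cover of $N$ corresponding to $\pi_1(S)$. This cover contains the space $Y$ of Proposition~\ref{prop:circuit}. Hence the conclusions of Theorem~\ref{thm:return} hold for $H=\pi_1(S)$ with $k=L$. Statements (a) and (b) follow as in the previous proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:raag}]
Suppose that $\Gamma$ has neither induced subgraph. By \cite{DVZ18}, an algorithm decides whether $H\cap K$ is finitely generated and, if it is, finds generators. Together with a solution of the word problem, this decides whether $H\cap K$ is trivial.

If $\Gamma$ has an induced path on four vertices, then $G$ contains the group $\pi_1(N_0)$ above. By Theorem~\ref{thm:main}(2b), no algorithm decides whether the fixed subgroup $H$ meets a given cyclic subgroup trivially.

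If $\Gamma$ has an induced square, we use Mihailova's argument \cite{Mih58}. Let $E$ be a torsion-free finitely presented group with unsolvable word problem \cite{CM99}, and let $F$ be a finitely generated free group mapping onto $E$. The group $G$ contains $F\times F$, and the fiber product $F\times_EF$ is finitely generated. For $1\ne w\in F$, it meets $\gen{(w,1)}$ nontrivially exactly when $w$ is trivial in $E$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hydra}]
The group $G_2$ is the fundamental group of the mapping torus of a Dehn twist, about the curve $a_1$, on a torus with one boundary component. This is a non-geometric graph manifold with one block. The algebraic intersection number with its JSJ torus is the exponent sum of $a_2$. Hence $c=ta_2^{-1}$ is crossing. Let $H\le G_2$ be the subgroup given by Theorem~\ref{thm:main}(2) for this element.

The last relation of $G_3$ can be rewritten as $a_3^{-1}ta_3=c$, so $G_3$ is an HNN extension of $G_2$ over a cyclic subgroup. The subgroups $G_2$ and $a_3^{-1}G_2a_3$ generate their amalgam over $\gen c$. Put $s=a_3^{-1}a_1a_3$. The subgroup $\gen{c,s}$ of $a_3^{-1}G_2a_3$ is free abelian with basis $c,s$, because it is conjugate to $\gen{t,a_1}$. Therefore $G_2$ and $s$ generate a copy of $\gen{G_2,s\mid sc=cs}$ in $G_3$, and hence in $G_d$ for all $d\ge3$.

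By Lemma~\ref{lem:letter}, membership in the finitely generated subgroup $\gen{H,s}$ of $G_d$ is undecidable. Since $G_d$ has solvable word problem, no computable function bounds the distortion of this subgroup.
\end{proof}

\end{document}
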